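\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\s}{\mathrm{s}}
\newcommand{\Av}{\mathsf{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hG}{\widehat G}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Zeros of Matrix OP and Spectral Type]
{Fine Structure of the Zeros of Matrix Orthogonal Polynomials:\\
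Ergodic Recursion Coefficients and Spectral Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the local structure of the zeros, at almost every energy, for arbitrary
bounded ergodic block Jacobi coefficients. This covers all bounded ergodic
Schr\"odinger operators on a strip. The zeros form a Fourier quasicrystal,
produced by the absolutely continuous spectrum, together with localized points,
produced by the singular spectrum. As a consequence the zeros detect the spectral
type. The spectrum is purely absolutely continuous if and only if they have
bounded local discrepancy. It is purely singular if and only if they are
unaffected, on the scale of their spacing, by cutting the sample in two.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

For periodic recursion coefficients, Simon \cite{Fine3} showed that the zeros of
orthogonal polynomials in the bands are locally equally spaced (clock behavior),
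and that their number in a band differs from the prediction of the density of
states by a bounded amount. For independent random coefficients one finds a
Poisson process instead \cite{Mol,Min}. Behind these results lies the expectation
that rigid zeros are the mark of absolutely continuous (a.c.) spectrum, and that
insensitivity to the boundary is the mark of its absence \cite{ET}. We prove both
statements, as equivalences, for ergodic operators on a line or a strip.

We consider the $d\times d$ matrix polynomials defined by $p_{-1}=0$, $p_0=1$ and
\begin{equation}\label{1.1}
xp_n(x)=A_{n+1}p_{n+1}(x)+B_{n+1}p_n(x)+A_n^*p_{n-1}(x).
\end{equation}
Here $T$ is an invertible ergodic map of a probability space $(\Omega,\bbP)$, and
\begin{equation}\label{1.2}
A_j=A(T^j\omega),\qquad B_j=B(T^j\omega),
\end{equation}
where $A,B$ are bounded and measurable, $A$ is invertible, and $B=B^*$. There are
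no further hypotheses. On $\ell^2(\bbZ;\bbC^d)$, let
\begin{equation}\label{1.3}
(Hu)_j=A_{j-1}^*u_{j-1}+B_ju_j+A_ju_{j+1}.
\end{equation}
By the zeros of $p_n$ we mean those of $\det p_n$. Counted with multiplicity, they
are the eigenvalues of the restriction $H_n$ of $H$ to $\{1,\dots,n\}$; see
\cite{DPS}. We study them near an energy $E$ through the measure
\begin{equation}\label{1.4}
\xi_n=\sum_{\det p_n(\lambda)=0}\delta_{n(\lambda-E)}.
\end{equation}

Let $\nu_j$ be the trace of the $(j,j)$ block of the spectral measure of $H$, with
Lebesgue decomposition $\nu_j=\nu_j^\ac+\nu_j^\s$. The density of states is
$k=\bbE\nu_0=k_\ac+k_\s$, where $k_\ac=\bbE\nu_0^\ac$ and $k_\s=\bbE\nu_0^\s$. We
write $\rho=\rho_\ac+\rho_\s$ for the derivatives of these measures at $E$. An
average of singular measures need not be singular, so $\rho_\s$ can be positive.
For example, $\rho_\s=\rho$ in the Anderson model on the line. The multiplicity of
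the a.c.\ spectrum of $H$ at $E$ is an even number $2r$, with $0\le r\le d$. When
$0<r<d$, extended and localized states can coexist at the same energy.

Our main results follow. In (1), (2) and (4), $E$ lies in an explicit set of full
Lebesgue measure.

\begin{enumerate}
\item[(1)] There are positive diagonal $r\times r$ matrices $L_\pm$, with
$\tr L_++\tr L_-=2\pi\rho_\ac$, and random unitaries $U,U_n'$ such that, up to an
error tending to zero in probability, $\xi_n$ is the sum of two parts. The first
consists of the zeros of
\begin{equation}\label{1.5}
F_n(z)=\det\bigl(1-Ue^{izL_-}U_n'e^{izL_+}\bigr),
\end{equation}
and its eigenfunctions spread evenly over the sample. The second is given by the
singular part of $H$. It has mean density $\rho_\s$ and is concentrated, on the
macroscopic scale, at isolated points of the sample (Theorem~\ref{T3.2}).

\item[(2)] If $\rho_\s=0$, the mean deviation of $\xi_n(I)$ from $\rho|I|$ is
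asymptotically at most $r$, for every bounded interval $I$. If $\rho_\s>0$, then
among intervals of length at most $R$ the mean deviation reaches order
$\sqrt{\log R}$, and the almost sure deviation reaches order $\log R$
(Theorem~\ref{T4.1}). The order $\log R$ is sharp.

\item[(3)] $H$ is almost surely purely a.c.\ on a Borel set $S$ if and only if the
zeros have bounded discrepancy at $k$-a.e.\ point of $S$. It is almost surely
purely singular on $S$ if and only if, at a.e.\ point of $S$, cutting the sample in
two leaves the nearby zeros asymptotically unchanged (Theorem~\ref{T4.3}).

\item[(4)] If $r=d$, the second part in (1) is absent and the asymptotics hold
almost surely (Theorem~\ref{T3.5}). For $d=1$ and $\rho>0$, clock behavior holds
almost surely if $r=1$ and fails almost surely if $r=0$.
\end{enumerate}

The function \eqref{1.5} has the form of the secular determinant of a quantum graph
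\cite{KSm}. By Kurasov and Sarnak \cite{KSa}, its zeros form a Fourier
quasicrystal: the Fourier transform of their counting measure is again a discrete
measure. For $r=1$ they form a clock. For $r\ge2$ they need not contain any infinite
arithmetic progression (Example~\ref{E3.4}).

In Section~\ref{s2}, we construct Floquet solutions and find the Green's function on
the scale $1/n$. Section~\ref{s3} contains the proof of (1) and the case $r=d$.
Section~\ref{s4} contains (2) and (3).

The closest earlier result is due to Avila, Last and Simon \cite{ALS}. Building on
Lubinsky's work on universality (see \cite{Lub}), they proved clock behavior a.e.\ on
the a.c.\ spectrum of scalar ergodic Jacobi matrices. This is the case $r=d=1$ of
(4). Eichinger, Luki\'c and Simanek \cite{ELS} obtained equal spacing without
ergodicity, and Eichinger, Luki\'c and Young \cite{ELY} treated two moving
endpoints. All three papers use $2\times2$ transfer matrices. For $0<r<d$ the
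transfer matrices typically grow exponentially, with no uniform splitting to isolate
the directions that do not grow. We therefore work with the resolvent, using
approximate correctors in the spirit of stochastic homogenization \cite{PV}.

In the converse direction, Last and Simon \cite{LS} proved that Poisson behavior
implies a positive Lyapunov exponent for scalar ergodic Schr\"odinger operators.
Bruneau, Jak\v si\'c, Last and Pillet \cite{BJLP} characterized scalar a.c.\ spectrum
by conductances integrated over energy. Some hypothesis such as ergodicity is needed
in (3), since Breuer \cite{Br} found purely singular measures with clock behavior.
Our lower bounds come from the theory of irregularities of distribution begun by Roth
\cite{Roth}, applied in the plane of position and energy. We do not identify the law
of the localized part in (1), which depends on the model.

\section{Floquet Solutions for Ergodic Coefficients}\label{s2}

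In this section, we construct a substitute for Floquet theory at a fixed energy. We
first collect the standard facts that we need.

Let $G_{jl}(\zeta)$ be the blocks of $(H-\zeta)^{-1}$. If $\partial\subset\bbZ$ is
finite, the restriction of $H$ to $\bbZ\setminus\partial$ has resolvent
\begin{equation}\label{2.1}
G_{jl}-G_{j\partial}\,G_{\partial\partial}^{-1}\,G_{\partial l}.
\end{equation}
Taking $\partial=\{s\}$ gives
\begin{equation}\label{2.2}
G_{jl}=G_{js}G_{ss}^{-1}G_{sl}\qquad\text{if } j\le s\le l\text{ or } l\le s\le j.
\end{equation}
For sequences $u,v$ of matrices with $d$ rows, define the Wronskian
\[
W_j(u,v)=i\bigl(u_j^*A_jv_{j+1}-u_{j+1}^*A_j^*v_j\bigr).
\]
It obeys
\begin{equation}\label{2.3}
W_j(u,v)-W_{j-1}(u,v)=i\bigl(u_j^*(Hv)_j-(Hu)_j^*v_j\bigr).
\end{equation}

\smallskip
\noindent{\bf Definition.} A point $E\in\bbR$ is \emph{regular} if the following hold.
\begin{enumerate}
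\item[(R1)] Almost surely, every $G_{jl}$ has finite nontangential limits
$G_{jl}(E\pm i0)$, every $\gamma_j:=G_{jj}(E+i0)$ is invertible, and the Poisson
integral of $\nu_0^\s$ tends to $0$ nontangentially at $E$.
\item[(R2)] The distribution functions of $k_\ac$ and $k_\s$ have finite derivatives
$\rho_\ac,\rho_\s$ at $E$, and $\pi\rho_\ac=\bbE\tr\Ima\gamma_0$.
\end{enumerate}

\smallskip
Lebesgue-a.e.\ $E$ is regular. This follows from the a.e.\ existence of boundary
values of Herglotz functions (applied also to $-G_{jj}^{-1}$), the differentiation
theorem, and Fubini's theorem. From now on, unless stated otherwise, $E$ is a fixed
regular point. Put
\begin{equation}\label{2.4}
K^0_{jl}=\frac1{2i}\bigl(G_{jl}(E+i0)-G_{jl}(E-i0)\bigr).
\end{equation}
The sites $0,1$ are cyclic for $H$, so the multiplicity of the a.c.\ spectrum at $E$
is the rank of $(K^0_{jl})_{j,l\in\{0,1\}}$. We write $o_P(1)$ for a quantity tending
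to $0$ in probability. Empty matrices have trace $0$ and determinant $1$.

\begin{theorem}\label{T2.1}
There are $r\in\{0,\dots,d\}$, nonrandom positive diagonal $r\times r$ matrices
$L_\pm$, and a measurable $d\times2r$ solution $\Phi=(\Phi^+,\Phi^-)$ of
$H\Phi=E\Phi$ with $\bbE\|\Phi_0\|^2<\infty$, such that the following hold almost
surely. Here $L=L_+\oplus L_-$ and $\Sigma=1\oplus(-1)$.
\begin{enumerate}
\item[(i)] $\Phi_{j+1}(\omega)=\Phi_j(T\omega)\Lambda(\omega)$, where $\Lambda$ is
unitary and commutes with $L$ and $\Sigma$. Moreover,
\begin{equation}\label{2.5}
W_j(\Phi,\Phi)=\Sigma,\qquad \frac1n\sum_{j=1}^n\Phi_j^*\Phi_j\to L.
\end{equation}
\item[(ii)] $K^0_{jl}=\frac12\Phi_j\Phi_l^*$. In particular, the a.c.\ multiplicity
is $2r$, and $\tr L=2\pi\rho_\ac$.
\item[(iii)] $i\Phi_j^{\pm*}\gamma_j^{-1}\Phi_j^\pm=1$, and the matrices
$-i\Phi_j^{\pm*}\gamma_j^{-1}\Phi_j^\mp$ are unitary.
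\end{enumerate}
\end{theorem}

\begin{theorem}\label{T2.2}
Fix $z$ with $\Ima z>0$. Let $m=n+1$ and $G=G(E+z/n)$, and set
\begin{equation}\label{2.6}
\hG_{jl}=i\,\Phi_j^\pm\exp\Bigl(izL_\pm\frac{|j-l|}n\Bigr)\Phi_l^{\pm*},
\qquad \pm=\sgn(j-l).
\end{equation}
Then, for $l=0$ and $l=m$,
\begin{equation}\label{2.7}
\frac1n\sum_{j=1}^n\bigl(\|G_{jl}-\hG_{jl}\|^2+\|G_{lj}-\hG_{lj}\|^2\bigr)=o_P(1).
\end{equation}
Also,
\begin{equation}\label{2.8}
G_{m0}-\hG_{m0}=o_P(1),\qquad G_{0m}-\hG_{0m}=o_P(1).
\end{equation}
\end{theorem}

{\it Remarks.} 1. The columns of $\Phi^+$ and $\Phi^-$ are waves of unit flux moving
to the right and to the left. The entries of $L_\pm$ are their inverse speeds.

\smallskip
2. For $d=1$, such solutions go back to Deift and Simon \cite{DS}; see also Kotani
\cite{Ko}. For Schr\"odinger operators on a strip, Kotani and Simon \cite{KoS}
identified $2r$ with the number of vanishing Lyapunov exponents. We do not use these
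results. The matrices in (iii) are reflection matrices, given by a formula of
Fisher--Lee type \cite{FL}.

\smallskip
We begin by constructing the solutions. Call a measurable family
$K=(K_{jl}(\omega))_{j,l\in\bbZ}$ of $d\times d$ matrices \emph{admissible} if it is
a positive semidefinite kernel, its columns solve $Hu=Eu$, and
\[
K_{jl}(T\omega)=K_{j+1,l+1}(\omega),\qquad \bbE\tr K_{00}<\infty.
\]
By (R1) and (R2), $K^0$ is admissible. The range of $K$, meaning the span of its
columns, is a subspace of the $2d$-dimensional space of solutions. Its dimension is
$T$-invariant, hence a.s.\ constant. A sum of admissible kernels is admissible, and
its range is the sum of the ranges. We may therefore fix an admissible $K$ of maximal
rank $q\le 2d$, and \emph{its range a.s.\ contains the range of any other admissible
kernel}.

$K$ is determined by its $2d\times2d$ block at the sites $0,1$. Factoring this block
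measurably, we get $K_{jl}=\Psi_j\Psi_l^*$, where $\Psi$ is a $d\times q$ solution with
independent columns. Two such factorizations differ by a unitary matrix, so
$\Psi_{j+1}(\omega)=\Psi_j(T\omega)\Lambda(\omega)$ with $\Lambda$ unitary.

By a \emph{field} we mean a measurable sequence $\chi$ of $d\times q$ matrices with
\[
\chi_{j+1}(\omega)=\chi_j(T\omega)\Lambda(\omega),\qquad \bbE\|\chi_0\|^2<\infty.
\]
Fields form a Hilbert space $\mathfrak F$ with inner product
$\langle\chi,\chi'\rangle=\bbE\tr\chi_0^*\chi_0'$. Formula \eqref{1.3} defines a
bounded self-adjoint operator on $\mathfrak F$. We also use the bounded operator
\[
(J\chi)_j=i(A_j\chi_{j+1}-A_{j-1}^*\chi_{j-1}).
\]

The map $(\omega,g)\mapsto(T\omega,\Lambda(\omega)g)$ preserves the product of $\bbP$
and Haar measure on the unitary group. Birkhoff's theorem for this map, applied to
$g^*\chi_0^*\chi_0'g$, shows that
\[
\Av(\chi,\chi')=\lim_{n\to\infty}\frac1n\sum_{j=1}^n\chi_j^*\chi_j'
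=\lim_{n\to\infty}\frac1n\sum_{j=-n}^{-1}\chi_j^*\chi_j'
\]
exists a.s. This random matrix is \emph{covariant}, meaning that
$\Av(\omega)=\Lambda(\omega)^*\Av(T\omega)\Lambda(\omega)$. By ergodicity of $T$, its
trace is $\langle\chi,\chi'\rangle$.

For $f:\bbR\to\bbC^q$, let $[\chi f]$ be the sequence $\chi_jf(j/n)$. Let
$\langle u,v\rangle_n=\frac1n\sum_ju_j^*v_j$, with norm $\|\cdot\|_n$. Approximation
by step functions shows that a.s., for all piecewise continuous $f,h$ of compact
support,
\begin{equation}\label{2.9}
\bigl\langle[\chi f],[\chi'h]\bigr\rangle_n\to\int f(t)^*\Av(\chi,\chi')h(t)\,dt.
\end{equation}

\begin{lemma}\label{L2.3}
After a change of basis in its columns, $\Psi$ obeys $\Av(\Psi,\Psi)=1$ and
$W_j(\Psi,\Psi)=V$, where $V$ is a nonrandom real diagonal matrix with decreasing
entries that commutes with $\Lambda$. The field $Y=J\Psi-\Psi V$ lies in the closure
of $(H-E)\mathfrak F$.
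\end{lemma}

\begin{proof}
Let $N=\Av(\Psi,\Psi)$. By covariance, its eigenvalues are nonrandom. If $\Pi$ is the
projection onto $\ker N$, then $\Psi\Pi$ is a field of squared norm $\tr\Pi N\Pi=0$.
Since the columns of $\Psi$ are independent, $\Pi=0$. Replace $\Psi$ by the field
$\Psi N^{-1/2}$.

By \eqref{2.3}, the Hermitian matrix $W_j(\Psi,\Psi)$ is independent of $j$. It is
therefore covariant and has nonrandom eigenvalues. Diagonalize it by a measurable
unitary matrix, and change $\Psi$ and $\Lambda$ accordingly. Covariance now says that
$\Lambda$ commutes with $V$.

The sums of $\Psi_j^*(J\Psi)_j$ and of $W_j(\Psi,\Psi)$ over $1\le j\le n$ differ by
boundary terms that are $o(n)$ a.s. Thus $\Av(\Psi,J\Psi)=V$ and $\Av(\Psi,Y)=0$.
Suppose that $\chi\in\mathfrak F$ and $H\chi=E\chi$. The kernel $\chi_j\chi_l^*$ is
admissible, so by maximality $\chi=\Psi C$ for some matrix $C(\omega)$. Hence
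$\langle\chi,Y\rangle=\tr C^*\Av(\Psi,Y)=0$. So $Y$ is orthogonal to the kernel of the
self-adjoint operator $H-E$ on $\mathfrak F$.
\end{proof}

The next lemma says that on slow modulations of $\Psi$, the operator $n(H-E)$ acts as
\[
D=-iV\frac d{dt}.
\]
Let $\Pi_\pm$ be the projections onto the positive and negative subspaces of $V$. Once
we know that $V$ is invertible, $(D-z)^{-1}$ is convolution with $\Gamma_z$, where for
$\Ima z>0$,
\begin{equation}\label{2.10}
\Gamma_z(t)=i|V|^{-1}e^{iztV^{-1}}\Pi_{\sgn t},\qquad
\Gamma_{\bar z}(t)=\Gamma_z(-t)^*.
\end{equation}

\begin{lemma}\label{L2.4}
$V$ is invertible. Let $z\in\bbC\setminus\bbR$ and $a\in\bbC^d$, and put
$u_j=G_{j0}(E+z/n)a$. Almost surely, for all piecewise continuous $h$ of compact
support,
\begin{equation}\label{2.11}
\bigl\langle[\Psi h],u\bigr\rangle_n\to\int h(t)^*\Gamma_z(t)\Psi_0^*a\,dt.
\end{equation}
\end{lemma}

\begin{proof}
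By the resolvent identity and (R1),
\begin{equation}\label{2.12}
\|u\|_n^2=\frac{a^*\Ima G_{00}(E+z/n)a}{\Ima z}\to\frac{a^*K^0_{00}a}{|\Ima z|}.
\end{equation}
In particular, $\|u\|_n$ is a.s.\ bounded.

For a field $\chi$ and $f\in C_c^\infty$, Taylor's formula and \eqref{2.9} give
\[
(H-E)[\chi f]=\bigl[((H-E)\chi)f\bigr]-\frac in\bigl[(J\chi)f'\bigr]+O(n^{-2}),
\]
where the error is measured in $\|\cdot\|_n$. So $w=[\Psi f]+\frac in[\chi f']$ obeys
\[
\bigl(n(H-E)-\bar z\bigr)w=\bigl[\Psi(D-\bar z)f\bigr]
-i\bigl[(Y-(H-E)\chi)f'\bigr]+O(n^{-1}).
\]
Since $(n(H-E)-z)u=n\delta_0a$, the inner product of the left side with $u$ is
$w_0^*a$. This tends to $f(0)^*\Psi_0^*a$. By \eqref{2.9}, the second term on the right
has limiting norm at most $\|Y-(H-E)\chi\|_{\mathfrak F}\|f'\|_2$. By
Lemma~\ref{L2.3}, this tends to zero along a sequence of fields $\chi$. Hence a.s., for
all $f\in C_c^\infty$,
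\begin{equation}\label{2.13}
\bigl\langle[\Psi(D-\bar z)f],u\bigr\rangle_n\to f(0)^*\Psi_0^*a.
\end{equation}

Let $\Pi_0$ project onto $\ker V$. If $f$ takes values in $\ker V$, then $Df=0$, and
\eqref{2.13} gives $|f(0)^*\Psi_0^*a|\le C(\omega)\|f\|_2$. This forces
$\Pi_0\Psi_0^*a=0$. As $a$ is arbitrary, the field $\Psi\Pi_0$ vanishes, so $\Pi_0=0$.

Now \eqref{2.13} is \eqref{2.11} for $h=(D-\bar z)f$. Such $h$ are dense in $L^2$, so
\eqref{2.9} and \eqref{2.12} give the general case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2.1}]
Put $L=|V|^{-1}$, $\Sigma=\sgn V$ and $\Phi=\Psi L^{1/2}$. Split $\Phi$ and $L$
according to the sign of $V$. Then (i) holds, except that we do not yet know that the
two blocks have the same size.

Let $u$ be as in Lemma~\ref{L2.4}. By \eqref{2.3}, for $s\ge1$,
\[
W_0(\Psi,u)=W_s(\Psi,u)-\frac{iz}n\sum_{j=1}^s\Psi_j^*u_j.
\]
Average this over $1\le s\le Mn$, where $M$ is an integer. By the Schwarz inequality,
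\eqref{2.9} and \eqref{2.12}, the average of $W_s$ is $O(M^{-1/2})$ as $n\to\infty$.
By \eqref{2.11}, the average of the last term tends to
\[
-iz\int_0^M\Bigl(1-\frac tM\Bigr)\Gamma_z(t)\Psi_0^*a\,dt.
\]
By \eqref{2.10}, $\int_0^\infty\Gamma_z(t)\,dt=-z^{-1}\Pi_\pm$ when $\pm\Ima z>0$.
Letting $n\to\infty$ and then $M\to\infty$, we obtain
$W_0(\Phi,G_{\cdot\,0}(E\pm i0))=i\Pi_\pm\Phi_0^*$. Covariance and \eqref{2.3} extend
this to
\begin{equation}\label{2.14}
W_j\bigl(\Phi,G_{\cdot\,l}(E\pm i0)\bigr)=
\begin{cases} i\Pi_\pm\Phi_l^*,& j\ge l,\\ -i\Pi_\mp\Phi_l^*,& j<l.\end{cases}
\end{equation}

By maximality, $K^0_{jl}=\Phi_jC_l$ for some matrices $C_l$. Taking the Wronskian with
$\Phi$ and using \eqref{2.14} gives $\Sigma C_l=\frac12\Sigma\Phi_l^*$. This proves the
formula in (ii). By (R2),
$2\pi\rho_\ac=\bbE\tr\Phi_0\Phi_0^*=\tr\Av(\Phi,\Phi)=\tr L$.

It suffices to prove (iii) for $j=0$. Write $\gamma^\pm=G_{00}(E\pm i0)$. For $l\le0$,
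use \eqref{2.2} at $E\pm i0$ with $s=0$, and apply $W_0(\Phi^\pm,\cdot)$ to both sides.
By \eqref{2.14},
\[
\Phi_l^{\pm*}=\Phi_0^{\pm*}(\gamma^\pm)^{-1}G_{0l}(E\pm i0).
\]
Taking adjoints,
\[
\Phi_l^\pm=G_{l0}(E\mp i0)(\gamma^\mp)^{-1}\Phi_0^\pm\qquad(l\le0).
\]
Now apply $W_{-1}(\Phi^\pm,\cdot)$. By \eqref{2.5} and \eqref{2.14}, we get
$\pm1=-i\Phi_0^{\pm*}(\gamma^\mp)^{-1}\Phi_0^\pm$. Since $\gamma^+=\gamma_0$ and
$\gamma^-=\gamma_0^*$, this is the first claim of (iii).

Finally, let $X=1-i\Phi_0^*\gamma_0^{-1}\Phi_0$. By (ii),
$\gamma_0-\gamma_0^*=i\Phi_0\Phi_0^*$, and multiplying out gives $X^*X=1$. We have just
shown that the diagonal blocks of $X$ vanish. So both off-diagonal blocks are
isometries. They are therefore square and unitary, and $q=2r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2.2}]
Let $z$ be any nonreal number, let $u$ be as in Lemma~\ref{L2.4}, and put
$h(t)=\Gamma_z(t)\Psi_0^*a$. By \eqref{2.10},
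$\|h\|_2^2=|\Phi_0^*a|^2/(2|\Ima z|)$. By Theorem~\ref{T2.1}(ii), this equals the limit
in \eqref{2.12}. If $h_M$ is $h$ cut off to $[-M,M]$, then \eqref{2.9} and
\eqref{2.11} give
\[
\|u-[\Psi h_M]\|_n^2\to\|h\|_2^2-\|h_M\|_2^2.
\]
Since $M$ is arbitrary, almost surely
\[
\frac1n\sum_{0<|j|\le n}\bigl\|G_{j0}(E+z/n)-\Psi_j\Gamma_z(j/n)\Psi_0^*\bigr\|^2\to0.
\]
For $\Ima z>0$ we have $\hG_{jl}=\Psi_j\Gamma_z((j-l)/n)\Psi_l^*$. Using the last limit
for $z$, and its adjoint for $\bar z$, we get \eqref{2.7} for $l=0$. Since $\Lambda$
commutes with $\Gamma_z$, we have $\hG_{jl}(T\omega)=\hG_{j+1,l+1}(\omega)$. So the case
$l=m$ follows from the same limit by stationarity.

For \eqref{2.8}, choose $s$ uniformly in $\{1,\dots,n\}$, independently of $\omega$. By
\eqref{2.7} and (R1), the differences
\[
G_{ms}-\hG_{ms},\qquad G_{ss}^{-1}-\gamma_s^{-1},\qquad G_{s0}-\hG_{s0}
\]
are $o_P(1)$. The matrices $\hG_{ms}$, $\gamma_s^{-1}$, $\hG_{s0}$ are bounded in
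probability. Thus \eqref{2.2} gives $G_{m0}=\hG_{ms}\gamma_s^{-1}\hG_{s0}+o_P(1)$. By
Theorem~\ref{T2.1}(iii), this product equals $\hG_{m0}$. The argument for $G_{0m}$ is
the same.
\end{proof}

\section{Zeros Near a Regular Energy}\label{s3}

In this section, we prove (1) of the introduction. We start with the zeros of the
functions that appear there.

\begin{lemma}\label{L3.1}
Let $U,U'$ be unitary, $\Theta(z)=Ue^{izL_-}U'e^{izL_+}$, and $F=\det(1-\Theta)$. The
zeros of $F$ are real. Their counting measure $Z$ obeys
\begin{equation}\label{3.1}
\bigl|Z(I)-\rho_\ac|I|\bigr|\le r
\end{equation}
for every bounded interval $I$. For $\Ima z>0$,
\begin{equation}\label{3.2}
\int\Ima\frac1{x-z}\,dZ(x)=\pi\rho_\ac-\Ima\frac{F'(z)}{F(z)}.
\end{equation}
\end{lemma}

\begin{proof}
$\Theta$ is a strict contraction in the upper half-plane, and $\Theta^{-1}$ is one in
the lower half-plane. So the zeros are real. On $\bbR$, $\Theta$ is unitary, and
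$-i\Theta^*\Theta'$ is positive definite with trace $\tr L=2\pi\rho_\ac$. Its
eigenvalues can therefore be written as $e^{i\theta_b(x)}$, $1\le b\le r$, with
$\theta_b$ real analytic, $\theta_b'>0$ and $\sum_b\theta_b'=2\pi\rho_\ac$. Counting the
passages of each $\theta_b$ through $2\pi\bbZ$ gives \eqref{3.1}.

On $\bbR$, $F(x)e^{-i\pi\rho_\ac x}$ is a constant multiple of
$\prod_b\sin(\theta_b(x)/2)$. So it is a multiple of a real entire function of
exponential type with real zeros. Hadamard's factorization gives \eqref{3.2}.
\end{proof}

Define the unitary matrices
\begin{equation}\label{3.3}
U=-i\Phi_0^{+*}\gamma_0^{-1}\Phi_0^-,\qquad
U_n'=-i\Phi_{n+1}^{-*}\gamma_{n+1}^{-1}\Phi_{n+1}^+,
\end{equation}
and let $Z_n$ count the zeros of \eqref{1.5}.

To record position as well as energy, we use two measures on $[0,1]\times\bbR$. For an
orthonormal basis of eigenvectors $u$ of $H_n$, with eigenvalues $\lambda_u$, put
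\[
\Xi_n=\sum_u\sum_{j=1}^n|u_j|^2\,\delta_{(j/n,\;n(\lambda_u-E))}.
\]
Its second marginal is $\xi_n$. Define $\eta_n$ from the singular part of the
whole-line operator by
\[
\int f\,d\eta_n=\sum_{j=1}^n\int f\bigl(j/n,\,n(y-E)\bigr)\,d\nu_j^\s(y),
\]
and let $\bar\eta_n$ be its second marginal. Random measures are given the vague
topology.

\begin{theorem}\label{T3.2}
Let $E$ be regular.
\begin{enumerate}
\item[(i)] For every $f\in C_c([0,1]\times\bbR)$,
\begin{equation}\label{3.4}
\int f\,d\Xi_n=\iint f(t,x)\,dt\,dZ_n(x)+\int f\,d\eta_n+o_P(1).
\end{equation}
In particular, $\xi_n-Z_n-\bar\eta_n\to0$ vaguely in probability.
\item[(ii)] $\bbE\eta_n\to\rho_\s\,dt\,dx$. The sequence $\eta_n$ is tight, and each of
its limits in distribution is an integer-valued measure with intensity at most
$\rho_\s\,dt\,dx$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Fix $z$ with $\Ima z>0$ and a real $\varphi\in C[0,1]$. Put $\zeta=E+z/n$, $m=n+1$
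and $\partial=\{0,m\}$. By \eqref{2.1},
\begin{equation}\label{3.5}
\int\frac{\varphi(t)}{x-z}\,d\Xi_n=\frac1n\sum_{j=1}^n\varphi(j/n)\tr G_{jj}
-\tr\bigl(G_{\partial\partial}^{-1}X_n\bigr),
\end{equation}
where $G=G(\zeta)$ and
$X_n=\frac1n\sum_{j=1}^n\varphi(j/n)G_{\partial j}G_{j\partial}$.

Consider the first term. The nonnegative random variables
$\Ima\int(y-\zeta)^{-1}d\nu_0^\ac(y)$ converge a.s.\ to $\tr\Ima\gamma_0$, by (R1). By
(R2) and Fatou's theorem on Poisson integrals, their means converge to
$\pi\rho_\ac=\bbE\tr\Ima\gamma_0$. By Scheff\'e's lemma they converge in $L^1$.
Stationarity and the ergodic theorem then give
\begin{equation}\label{3.6}
\Ima\frac1n\sum_{j=1}^n\varphi(j/n)\tr G_{jj}
-\int\varphi(t)\Ima\frac1{x-z}\,d\eta_n\to\pi\rho_\ac\int_0^1\varphi
\end{equation}
in $L^1(\bbP)$.

For the second term, set
\[
\cG=\begin{pmatrix}\gamma_0&0\\0&\gamma_m\end{pmatrix},\quad
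\cP=i\begin{pmatrix}0&\Phi_0^-\\\Phi_m^+&0\end{pmatrix},\quad
\cQ=\begin{pmatrix}\Phi_0^{+*}&0\\0&\Phi_m^{-*}\end{pmatrix},\quad
\cE=e^{izL}.
\]
By stationarity, $\cG^{-1}$, $\cP$ and $\cQ$ are bounded in probability. By (R1) and
\eqref{2.8},
\[
G_{\partial\partial}=\cG+\cP\cE\cQ+o_P(1).
\]
By \eqref{3.3},
\[
-\cQ\cG^{-1}\cP=\begin{pmatrix}0&U\\U_n'&0\end{pmatrix}=:\cU.
\]
The matrix $\cU$ is unitary, and $\det(1-\cU\cE)=F_n(z)$. Since $\|\cE\|<1$,
\[
(\cG+\cP\cE\cQ)^{-1}=\cG^{-1}-\cG^{-1}\cP\cE(1-\cU\cE)^{-1}\cQ\cG^{-1}
\]
is bounded in probability. It therefore differs from $G_{\partial\partial}^{-1}$ by
$o_P(1)$, and
\begin{equation}\label{3.7}
\cQ G_{\partial\partial}^{-1}\cP=-(1-\cU\cE)^{-1}\cU+o_P(1).
\end{equation}

By \eqref{2.7} and the Schwarz inequality, we may replace $G$ by $\hG$ in $X_n$. By
\eqref{2.6},
\begin{align*}
\hG_{\partial j}&=\cP\,\bigl(e^{izL_+(m-j)/n}\oplus e^{izL_-j/n}\bigr)\,\Phi_j^*,\\
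\hG_{j\partial}&=i\,\Phi_j\,\bigl(e^{izL_+j/n}\oplus e^{izL_-(m-j)/n}\bigr)\,\cQ.
\end{align*}
The mean of $\Phi_j^*\Phi_j$ is the diagonal matrix $L$, and the product of the two
exponential factors is $\cE+O(1/n)$. So \eqref{2.9} gives
$X_n=(\int\varphi)\,\cP\,iL\cE\,\cQ+o_P(1)$. Combining this with \eqref{3.7},
\begin{align*}
\tr\bigl(G_{\partial\partial}^{-1}X_n\bigr)
&=-\Bigl(\int\varphi\Bigr)\tr\bigl[(1-\cU\cE)^{-1}\cU\,iL\cE\bigr]+o_P(1)\\
&=\Bigl(\int\varphi\Bigr)\frac{F_n'(z)}{F_n(z)}+o_P(1).
\end{align*}
Together with \eqref{3.5}, \eqref{3.6} and \eqref{3.2}, this proves \eqref{3.4} for
$f(t,x)=\varphi(t)\Ima(x-z)^{-1}$.

The integral of $(1+x^2)^{-1}$ against $Z_n$ is bounded, by \eqref{3.1}. Its integral
against $\eta_n$ has mean tending to $\pi\rho_\s$, by (R2). By what we just proved, its
integral against $\Xi_n$ is also bounded in probability. The functions
$(1+x^2)\Ima(x-z)^{-1}$ span a dense subspace of $C(\bbR\cup\{\infty\})$, by uniqueness
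in the Herglotz representation. Uniform approximation now gives \eqref{3.4} for all
$f\in C_c$.

\smallskip
(ii) The convergence of $\bbE\eta_n$ is (R2), and it implies tightness. Let $\eta$ be a
limit. Fatou's lemma bounds its intensity by $\rho_\s\,dt\,dx$. In particular, $\eta$
a.s.\ gives no mass to the boundary of a fixed rectangle.

Fix $t\in(0,1]$ and let $n'=\lfloor tn\rfloor$. For $f\in C_c(\bbR)$, part (i) at size
$n'$ gives
\begin{equation}\label{3.8}
\begin{split}
\int_{[0,t]\times\bbR}f(x)\,d\eta_n&=\int f(nx/n')\,d\bar\eta_{n'}\\
&=\int f(x/t)\,d(\xi_{n'}-Z_{n'})+o_P(1).
\end{split}
\end{equation}
Pass to a subsequence along which $(\eta_n,\xi_{n'},Z_{n'})$ converges in distribution.
Vague limits of counting measures are integer-valued. So $\eta([0,t]\times\cdot\,)$ is
a.s.\ a difference of integer-valued measures. Hence $\eta$ is a.s.\ integer-valued on
all rectangles with rational corners, and so on all bounded Borel sets.
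\end{proof}

We record two consequences for later use. By \eqref{2.1}, $(H_n-\zeta)^{-1}$ and the
compression of $G(\zeta)$ to $\{1,\dots,n\}$ differ by an operator of rank at most $2d$
and norm at most $2/\Ima\zeta$. So the last term in \eqref{3.5}, with $\varphi=1$ and
$z=i$, has modulus at most $4d$. By \eqref{3.6},
\begin{equation}\label{3.9}
\int\frac{d\xi_n-d\bar\eta_n}{1+x^2}\quad\text{is uniformly integrable.}
\end{equation}

\begin{corollary}\label{C3.3}
For every bounded interval $I$,
\begin{equation}\label{3.10}
\bigl|\xi_n(I)-\bar\eta_n(I)-\rho_\ac|I|\bigr|\le r+o_P(1).
\end{equation}
\end{corollary}

\begin{proof}
Bound the indicator of $I$ above and below by continuous functions that agree with it
outside the $\delta$-neighborhoods of the endpoints. Apply Theorem~\ref{T3.2}(i) and
\eqref{3.1}. The mean $\bar\eta_n$-mass of these neighborhoods tends to at most
$4\delta\rho_\s$, so we may let $\delta\downarrow0$.
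\end{proof}

{\it Remark.} If $r\ge1$, then \eqref{3.10} shows that a given interval of length greater
than $r/\rho_\ac$ contains a point of $\xi_n$ with probability tending to one. The Poisson
process and the sine processes of random matrix theory have arbitrarily long gaps. So on
a strip of fixed width, none of them can occur at a regular energy with $r\ge1$, even
along a subsequence.

\begin{example}\label{E3.4}
Let $0<b<4$, and let $H$ be the pentadiagonal Toeplitz operator with symbol
$2\cos2\theta+2b\cos\theta$ (compare \cite{BG}). Grouping the sites in pairs puts it in
the form \eqref{1.3}, with $d=2$ and constant coefficients. For
$-2-b^2/4<\lambda<2-2b$, the symbol takes the value $\lambda$ at two points
$\theta_1,\theta_2\in(0,\pi)$, so $r=2$. Solving separately for even and odd
eigenvectors, one finds that $\lambda$ is an eigenvalue of $H_n$ exactly when
\[
\sin\bigl((n+1)(\theta_1-\theta_2)\bigr)
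=\pm\kappa\sin\bigl((n+1)(\theta_1+\theta_2)\bigr).
\]
Here $\kappa=(\tau_2-\tau_1)/(\tau_2+\tau_1)$ with $\tau_j=\tan(\theta_j/2)$, so
$0<|\kappa|<1$.

On the scale $1/n$, the limiting equations are
$\sin^2(\ell x+\phi)=\kappa^2\sin^2(\ell'x+\phi')$, where $\ell=\theta_1'-\theta_2'$ and
$\ell'=\theta_1'+\theta_2'$ at $E$. Since
$\theta_1'/\theta_2'=-\sin\theta_2/\sin\theta_1$ is analytic and nonconstant,
$\ell'/\ell$ is irrational for all but countably many $E$. If the equation holds on an
infinite arithmetic progression of step $s$, comparing Fourier coefficients along the
progression gives $2\ell s,2\ell's\in\pi\bbZ$. So for these $E$, the limit sets contain
no such progression. \qed
\end{example}

When all channels are open, we can say more.

\begin{theorem}\label{T3.5}
Let $E$ be regular with $r=d$. Then $\rho_\s=0$, and almost surely $\xi_n-Z_n\to0$
vaguely.
\end{theorem}

\begin{proof}
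We use variation of parameters, as in \cite{AK,ALS}. The columns of $\Phi$ now span all
solutions. So any sequence $u$ can be written as $u_j=\Phi_jc_j$,
$u_{j+1}=\Phi_{j+1}c_j$, with a unique $c_j$. By \eqref{2.3} and \eqref{2.5},
\begin{equation}\label{3.11}
c_j-c_{j-1}=i\Sigma\Phi_j^*((H-E)u)_j.
\end{equation}
If $Hu=(E+z/n)u$, it follows that $c_n=M_n(z)c_0$, where
\[
M_n(z)=\Bigl(1+\frac{iz}n\Sigma\Phi_n^*\Phi_n\Bigr)\cdots
\Bigl(1+\frac{iz}n\Sigma\Phi_1^*\Phi_1\Bigr).
\]
Divide $\{1,\dots,n\}$ into $N$ nearly equal blocks. By \eqref{2.5}, the product over a
block is $1+iz\Sigma L/N+O(N^{-2})+o(1)$ as $n\to\infty$. Hence a.s.\
$M_n(z)\to e^{iz\Sigma L}$, locally uniformly in $z$.

By Theorem~\ref{T2.1}(iii), the square matrices $\Phi_j^\pm$ are invertible, and
\[
U=-(\Phi_0^+)^{-1}\Phi_0^-,\qquad U_n'=-(\Phi_{n+1}^-)^{-1}\Phi_{n+1}^+.
\]
So the matrix solution with $c_0=\binom U1$ vanishes at $0$, and $\det p_n(E+z/n)$ is a
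nonzero constant times
\[
\det\Bigl[(-U_n',\,1)\,M_n(z)\tbinom U1\Bigr]=e^{-iz\tr L_-}F_n(z)+o(1).
\]
Hurwitz's theorem, applied along subsequences on which $U_n'$ converges, gives
$\xi_n-Z_n\to0$.

By Theorem~\ref{T3.2}, $\bar\eta_n([-1,1])=o_P(1)$, while its mean tends to $2\rho_\s$.
It remains to show that it is uniformly integrable. Put
$\sigma_n=\frac1n\sum_{j=1}^n\|\Phi_j\|^2$, which converges in $L^1$. By \eqref{3.9}, it
suffices to prove that, for all $R>0$,
\begin{equation}\label{3.12}
\xi_n([-R,R])\le2d(1+2R\sigma_n).
\end{equation}
Mark the site $1$. After each marked site, mark the first site at which the sum of
$\|\Phi_j\|^2$ over the subsequent sites exceeds $n/2R$. At most $1+2R\sigma_n$ sites in
$\{1,\dots,n\}$ are marked. If \eqref{3.12} fails, the spectral subspace of $H_n$ for
$[E-R/n,E+R/n]$ contains some $u\ne0$ whose extension by zero has $c_j=0$ at every marked
site. Apply \eqref{3.11} and the Schwarz inequality on each run of unmarked sites. This
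gives
\[
\|u\|\le\frac n{2R}\|(H_n-E)u\|\le\frac12\|u\|,
\]
a contradiction.
\end{proof}

\section{Zeros and Spectral Type}\label{s4}

In this section, we recover the spectral type from the zeros. We need two classical
facts.

First, removing one bond from a finite block Jacobi matrix is a perturbation with at most
$d$ positive and $d$ negative eigenvalues. So it changes the number
$\mathcal N_n(\omega,y)$ of eigenvalues of $H_n$ in $(-\infty,y]$ by at most $d$. Cutting
a long sample into pieces of length $n$ gives
\begin{equation}\label{4.1}
\bigl|\bbE\,\mathcal N_n(\cdot,y)-nk((-\infty,y])\bigr|\le d.
\end{equation}

Second, there is an absolute $c>0$ with the following property. For any $N\ge2$ points in
$[0,1]^2$, repetitions allowed, and $\lambda=N$, the function
\[
\Delta(t,y)=\#\{\text{points in }[0,t]\times[0,y]\}-\lambda ty
\]
obeys $\|\Delta\|_\infty\ge c\log N$ (Schmidt \cite{Sch}) and
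$\|\Delta\|_1\ge c\sqrt{\log N}$ (Hal\'asz \cite{Hal}). Now let $\lambda\ge4$ be real and
$N\ge0$ arbitrary. Replacing $\lambda$ by $N$ changes $\Delta$ by at most
$|N-\lambda|=|\Delta(1,1)|$, and either $N\ge\lambda/2$ or $|\Delta(1,1)|\ge\lambda/2$.
So, with a smaller $c$,
\begin{equation}\label{4.2}
\|\Delta\|_\infty\ge c\log\lambda,\qquad
\|\Delta\|_1+|\Delta(1,1)|\ge2c\sqrt{\log\lambda}.
\end{equation}

\begin{theorem}\label{T4.1}
Let $E$ be regular.
\begin{enumerate}
\item[(a)] If $\rho_\s=0$, then for every bounded interval $I$,
\[
\limsup_{n\to\infty}\bbE\bigl|\xi_n(I)-\rho|I|\bigr|\le r.
\]
\item[(b)] If $\rho_\s>0$, then for every integer $R\ge4/\rho_\s$,
\begin{equation}\label{4.3}
\sup_{0<x\le R}\ \limsup_{n\to\infty}\bbE\bigl|\xi_n((0,x])-\rho x\bigr|
\ge c\sqrt{\log(\rho_\s R)}-r,
\end{equation}
and almost surely
\begin{equation}\label{4.4}
\sup_{0<x\le R}\ \limsup_{n\to\infty}\bigl|\xi_n((0,x])-\rho x\bigr|
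\ge c\log(\rho_\s R)-r.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
(a) If $\rho_\s=0$, then $\int(1+x^2)^{-1}d\bar\eta_n\to0$ in $L^1$. By \eqref{3.9},
$\xi_n(I)$ is uniformly integrable. Now take expectations in \eqref{3.10}.

\smallskip
(b) For $0<t\le1$ and $0<x\le R$, put $n'=\lfloor tn\rfloor$ and
\[
\Delta_n(t,x)=\eta_n([0,t]\times(0,x])-\rho_\s tx.
\]
We have $\eta_n([0,t]\times(0,x])=\bar\eta_{n'}((0,xn'/n])$. By (R2), this differs from
$\bar\eta_{n'}((0,tx])$ by $o(1)$ in $L^1$. Hence \eqref{3.10} gives
\begin{equation}\label{4.5}
|\Delta_n(t,x)|\le\bigl|\xi_{n'}((0,tx])-\rho tx\bigr|+r+o_P(1).
\end{equation}
Let $\eta$ be a limit of $\eta_n$ in distribution, and define $\Delta_\infty$ from $\eta$
in the same way. Along the chosen subsequence, $\Delta_n(t,x)\to\Delta_\infty(t,x)$ in
distribution. By Theorem~\ref{T3.2}(ii), $\eta$ is a counting measure. So \eqref{4.2}
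applies a.s.\ to $\Delta_\infty(t,Ry)$, with $\lambda=\rho_\s R$.

Let $b$ be the left side of \eqref{4.3}. By \eqref{4.5} and Fatou's lemma,
$\bbE|\Delta_\infty(t,x)|\le b+r$ for all $t,x$. Taking expectations in the second
inequality of \eqref{4.2} gives \eqref{4.3}.

For \eqref{4.4}, fix a number $b$. Let $\mathcal A$ be the event that
$\limsup_n|\xi_n((0,x])-\rho x|\le b$ for all rational $x\in(0,R]$, and suppose
$\bbP(\mathcal A)>0$. Pass to a limit in distribution of the pair
$(\eta_n,1_{\mathcal A})$. By \eqref{4.5}, with probability at least $\bbP(\mathcal A)$,
we have $|\Delta_\infty(t,x)|\le b+r$ for all rational $t,x$. By monotonicity, the bound
then holds for all $t,x$. The first inequality of \eqref{4.2} gives
$b+r\ge c\log(\rho_\s R)$.
\end{proof}

{\it Remark.} Let $d=1$, and let $E$ be regular with $\rho>0$. Clock behavior at $E$ means
that, for each fixed $j$, the $j$-th gap of $\xi_n$ counted from the origin tends to
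$1/\rho$. If $r=1$, this holds a.s.\ by Theorem~\ref{T3.5}, which recovers the spacing
theorem of \cite{ALS}. If $r=0$, then $\rho_\s=\rho>0$. Clock behavior would bound the left
side of \eqref{4.4} by $1$, so it fails a.s. This completes (4) of the introduction.

\begin{example}\label{E4.2}
The order $\log R$ in \eqref{4.4} cannot be improved. Let $T$ be rotation of $\bbR/\bbZ$
by the golden mean $\alpha$, and let $A,B$ be Lipschitz. We count at Fibonacci lengths
$q$, an idea taken from \cite{JK}.

Any $\omega'$ is within $2/q$ of some $\omega+j\alpha$ with $0\le j<q$, and $q\alpha$ is
within $1/q$ of an integer. So after removing one bond from each and reordering the sites,
$H_q(\omega)$ and $H_q(\omega')$ differ by at most $C/q$ in norm. Averaging over $\omega'$
and using \eqref{4.1},
\[
\bigl|\mathcal N_q(\omega,y)-qk((-\infty,y])\bigr|
\le3d+qk\bigl([y-C/q,\,y+C/q]\bigr).
\]
Let $E$ be regular, $R\ge2$, $n/R\le q\le n$ and $|y-E|\le R/n$. As $n\to\infty$, the right
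side tends to $3d+2C\rho$.

Now write $n$ as a sum of distinct nonconsecutive Fibonacci numbers, and cut the sample
accordingly. There are $O(\log R)$ pieces of length at least $n/R$, and each contributes
$O(1)$ to the error in counting $(E,E+x/n]$. The remaining pieces together fit inside one
Fibonacci block of length between $n/R$ and $2n/R$, so they also contribute $O(1)$. Thus
the left side of \eqref{4.4} is $O(\log R)$.

This applies to the supercritical almost Mathieu operator. It has no a.c.\ spectrum, and
its density of states is absolutely continuous \cite{AD}. So $\rho_\s>0$ at $k$-a.e.\ $E$.
\qed
\end{example}

The next two notions make sense at every real $E$ and involve only finite samples.

\smallskip
\noindent{\bf Definition.} The zeros are \emph{rigid} at $E$ if there are finite constants
$\rho',C$ such that $\limsup_n\bbE|\xi_n(I)-\rho'|I||\le C$ for all bounded intervals $I$.

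They \emph{decouple} at $E$ if, for every $t\in(0,1)$ and $f\in C_c(\bbR)$,
\[
\tr f\bigl(n(H_n-E)\bigr)-\tr f\bigl(n(H_n^t-E)\bigr)=o_P(1).
\]
Here $H_n^t$ is $H_n$ with the bond between $\lfloor tn\rfloor$ and $\lfloor tn\rfloor+1$
removed.

\smallskip
Decoupling is the first step in the proofs of Poisson statistics in \cite{Mol,Min}, where
it is derived from localization estimates.

\begin{theorem}\label{T4.3}
At a regular energy, the zeros are rigid if and only if $\rho_\s=0$, and they decouple if
and only if $r=0$. Consequently, for every Borel set $S\subset\bbR$:
\begin{enumerate}
\item[(a)] $H$ is almost surely purely a.c.\ on $S$ if and only if the zeros are rigid at
$k$-a.e.\ $E\in S$.
\item[(b)] $H$ is almost surely purely singular on $S$ if and only if the zeros decouple at
Lebesgue-a.e.\ $E\in S$.
\end{enumerate}
\end{theorem}

\begin{proof}
At a regular energy, \eqref{4.1} forces $\rho'=\rho$ in the definition of rigidity. So the
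first claim follows from Theorem~\ref{T4.1}.

For the second, $H_n^t$ is the direct sum of $H_{n'}(\omega)$ and $H_{n-n'}(T^{n'}\omega)$,
where $n'=\lfloor tn\rfloor$. Apply Theorem~\ref{T3.2} to these two matrices, rescaling as
in \eqref{3.8}, and to $H_n$. The terms coming from the measures $\nu_j^\s$ cancel exactly.
If $r=0$, nothing else remains, so the zeros decouple.

Suppose that $r\ge1$ and that the zeros decouple. The zeros of the functions in
Lemma~\ref{L3.1} depend continuously on $U,U'$, which range over a compact group. So for
each $t$ there are three such functions $F,F_{(1)},F_{(2)}$ for which $F(z)$ and
$F_{(1)}(tz)F_{(2)}((1-t)z)$ have the same zeros. By \eqref{3.2}, their logarithmic
derivatives differ by a real constant. Both functions tend to $1$ as $z\to i\infty$, so
\begin{equation}\label{4.6}
F(z)=F_{(1)}(tz)\,F_{(2)}((1-t)z).
\end{equation}
Let $\ell>0$ be the smallest diagonal entry of $L$. Each of $F,F_{(1)},F_{(2)}$ is a finite
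sum $1+\sum c_\mu e^{i\mu z}$ with $\ell\le\mu\le\tr L$, and $|c_{\tr L}|=1$. Choose $t$ with
$t\tr L<(1-t)\ell$. The lowest nonzero frequency of $F_{(1)}(tz)$ then survives on the right
side of \eqref{4.6}. It is smaller than $\ell$, so it does not occur on the left. This is a
contradiction.

\smallskip
(a) $H$ is a.s.\ purely a.c.\ on $S$ exactly when $k_\s(S)=0$. In that case $k$ is absolutely
continuous on $S$, and $\rho_\s=0$ a.e.\ on $S$. So the zeros are rigid at $k$-a.e.\ point of
$S$.

Conversely, by \eqref{4.1}, rigidity at $E$ implies that $nk((E-1/n,E+1/n])$ is bounded. This
fails almost everywhere with respect to the Lebesgue-singular part of $k$. So if the zeros
are rigid $k$-a.e.\ on $S$, then $k$ is absolutely continuous on $S$, and hence so is $k_\s$.
Then $k$-a.e.\ point of $S$ is regular and has $\rho_\s=0$. Since $k_\s\le k$, we conclude
that
\[
k_\s(S)=\int_{S\cap\{\rho_\s=0\}}\rho_\s\,dE=0.
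\]

(b) $H$ is a.s.\ purely singular on $S$ exactly when $k_\ac(S)=\int_S\rho_\ac\,dE=0$. Since
$2\pi\rho_\ac=\tr L$, this means that $r=0$ a.e.\ on $S$.
\end{proof}

\end{document}
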